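# Analytic long-crested water waves of any amplitude are transversely unstable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider real analytic, space periodic, two-dimensional gravity water waves whose surface particles move periodically, or quasi-periodically with Diophantine frequencies. We prove that every such wave, except still water, is exponentially unstable under three-dimensional perturbations, for any amplitude and any finite or infinite depth. In particular this holds for all smooth Stokes waves and all analytic time-periodic standing waves. The proof is not perturbative. We develop a Kotani theory in which the squared transverse wave number is the spectral parameter, and show that stability makes a Green function reflectionless. We then prove that this is impossible if the free surface stretches.

**Contents.** 1. Introduction and main result. 2. The linearized equations in particle labels. 3. Normal form and Green function. 4. Vanishing exponents and the reflectionless property. 5. Expansion of the Green function and rigidity. 6. Proof of Theorem 1.3 and Corollary 1.4.

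## 1. Introduction and main result

A water wave is *long-crested* if it does not depend on the horizontal coordinate along its crests. Whether a periodic train of such waves can be stable is a question that goes back to Benjamin, Feir, Whitham and Zakharov. The rigorous answers obtained so far concern Stokes waves, which are steady in a moving frame.

- *Small Stokes waves, longitudinal perturbations.* The Benjamin–Feir instability was proved by Bridges–Mielke [BrM] and Nguyen–Strauss [NS]. Berti–Maspero–Ventura described the spectrum near the origin in [BMV1, BMV2], and settled the critical depth $1.363\ldots$ in [BMV3] by a fourth order expansion.
- *Small Stokes waves, transverse perturbations.* The instabilities computed by McLean [McL] were established by Creedon–Nguyen–Strauss [CNS] and Jiao–Rodrigues–Sun–Yang [JRSY]. They are described in detail by Berti–Maspero–Radakovic [BMR] and He–Cao–Xiao [HCX].
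- *Large Stokes waves.* Rodrigues–Sun–Yang [RSY] proved longitudinal instability along the global branch in finite depth, outside an exceptional set of waves. They continue instability indices analytically from small amplitude.

All these proofs ultimately rest on checking that a coefficient of a small amplitude expansion is not zero.

There are also many genuinely time dependent waves. Small standing waves were constructed in [PT, IPT], and small quasi-periodic waves in [BBHM, BFM]. Large standing waves and their perturbations have been studied numerically, see [BS, WY]. We know of no instability theorem for time dependent waves of arbitrary amplitude. For them there is no autonomous eigenvalue problem and, because of small divisors, no known analytic branch along which an index could be continued.

We show that a single mechanism makes steady and unsteady waves unstable. Informally, the result is the following.

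**Theorem 1.1. (Transverse instability at any amplitude)** *Apart from still water, every real analytic long-crested wave whose surface particles move quasi-periodically, with Diophantine frequencies, is exponentially unstable under three-dimensional perturbations. For each longitudinal Floquet exponent there are growing perturbations with arbitrarily large transverse wave number.*

The precise statements are Theorem 1.3 and Corollary 1.4.

### Main result

**The water waves equations.** Let $(x,x_\perp)$ be the horizontal coordinates and $y$ the vertical one. Gravity equals $1$ and the fluid occupies $-\mathtt h<y<\eta$, with $\mathtt h\in(0,\infty]$. The elevation $\eta$ and the trace $\psi$ of the velocity potential solve
$$
\eta_t=G(\eta)\psi,\qquad \psi_t=-\eta-\frac{|\nabla\psi|^2}2+\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)},\tag{1.1}
$$
where $G(\eta)$ is the Dirichlet–Neumann operator. By a long-crested solution we mean one that is independent of $x_\perp$ and $2\pi$-periodic in $x$.

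Let $(V,B)$ be its velocity at the surface. The surface particle with label $\alpha$ is at
$$Z(t,\alpha)=X+i\eta(t,X),\qquad X_t=V(t,X),\qquad X_\alpha>0 .$$
At the surface, Euler's equation reads
$$
Z_{tt}+i=\frac{iZ_\alpha}{m},\qquad m:=\frac{X_\alpha}{\mathfrak a},\qquad \mathfrak a:=1+\operatorname{Im}Z_{tt}.\tag{1.2}
$$
The Taylor coefficient $\mathfrak a$ is positive for every smooth solution [Wu, La].

**Definition 1.2.** An *analytic quasi-periodic wave* is a family of long-crested solutions, indexed by $\theta\in\mathbb T^\nu$, whose surface particles can be labelled so that
$$
Z(t,\alpha)=\alpha+\mathtt v t+\zeta(\theta+\omega t,\alpha).\tag{1.3}
$$
Here $\mathtt v\in\mathbb R$, the function $\zeta:\mathbb T^\nu\times\mathbb T\to\mathbb C$ is real analytic, and $|\omega\cdot k|\ge c|k|^{-C}$ for all $k\in\mathbb Z^\nu\setminus\{0\}$.

If $\nu=1$, any $\omega\neq0$ is allowed.

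**Linearization.** We linearize (1.1) at a long-crested solution, with perturbation $e^{i\ell x_\perp}(\hat\eta,\hat\psi)(t,x)$. In terms of the good unknown $\phi=\hat\psi-B\hat\eta$ one obtains [La]
$$
\hat\eta_t+\partial_x(V\hat\eta)=G_\ell\phi,\qquad \phi_t+V\phi_x+\mathfrak a\hat\eta=0,\tag{1.4}
$$
where $G_\ell$ is the Dirichlet–Neumann operator of $\partial_x^2+\partial_y^2-\ell^2$. We impose the Floquet condition
$$(\hat\eta,\phi)(t,x+2\pi)=e^{2\pi i\mu}(\hat\eta,\phi)(t,x),\qquad \mu\in[0,1).$$
Let $U(t;\theta)$ be the propagator of (1.4) on the energy space $L^2\times H^{1/2}$. Its Lyapunov exponent is
$$
\lambda(\mu,\ell):=\lim_{t\to+\infty}\frac1t\int_{\mathbb T^\nu}\log\|U(t;\theta)\|\,d\theta ,
$$
with $d\theta$ normalized. Other Sobolev norms give the same value (Lemma 3.2).

**Theorem 1.3. (Positive Lyapunov exponents)** *Let $\mathtt h\in(0,\infty]$, and consider an analytic quasi-periodic wave other than still water. For every $\mu\in[0,1)$ and every $\ell_0>0$, the set*
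$$\{\ell>\ell_0:\ \lambda(\mu,\ell)>0\}$$
*has positive Lebesgue measure. For each $\ell$ in this set and almost every $\theta$, system (1.4) has a solution with $\limsup_{t\to+\infty}t^{-1}\log\|(\hat\eta,\phi)(t)\|=\lambda(\mu,\ell)$.*

**Corollary 1.4. (Unstable Floquet multipliers)** *Consider a real analytic long-crested solution, other than still water, such that $(\eta,\psi_x)(t+T,x+x_0)=(\eta,\psi_x)(t,x)$. Assume one of the following.*

*(a) It is a traveling wave, with speed $c$ and $x_0=cT$.*

*(b) It is a standing wave: $x_0=0$, $\eta$ is even in $t$ and $\psi_x$ is odd in $t$.*

*(c) The return map $X(0,\alpha)\mapsto X(T,\alpha)-x_0$ has a Diophantine rotation number.*

*Then, for every $\mu$, there is an open unbounded set of $\ell>0$ for which (1.4) has a nonzero smooth solution with*
$$(\hat\eta,\phi)(t+T,x+x_0)=\varrho\,(\hat\eta,\phi)(t,x),\qquad|\varrho|>1 .$$
*In case (a), the linearized operator in the moving frame has an eigenvalue with positive real part.*

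Smooth traveling waves are analytic [Le]. Thus case (a) covers all of them, with no exceptional depth or amplitude, and with no assumption of symmetry or of lying on the Stokes branch.

**Remark.** The result is linear and gives no lower bound for the growth rates. Analyticity is essential to the proof. The waves of [PT, IPT, BBHM, BFM] are constructed with finite regularity, and we do not prove that they are analytic. For time dependent waves, the theorem therefore says that no wave is both stable and of the kind in Definition 1.2. Finite regularity remains open.

**Ideas and scheme of proof.** In particle labels, (1.4) becomes the operator valued Hill equation
$$(m\varphi_t)_t+\mathcal G(t,z)\varphi=0,\qquad z=\ell^2,$$
and $\mathcal G$ is monotone in $z$ (Section 2). Monotonicity in $\ell$ was used for solitary waves by Rousset–Tzvetkov [RT]. Here we regard $z$ as a spectral parameter and time as the space variable of a Schrödinger-type operator.

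In Section 3 we construct the Green function for complex $z$. We use the pseudo-differential reduction of [IPT, AB, BBHM].

In Section 4 we prove that, if $\lambda$ vanishes on a half-line, the Green function is reflectionless there. This extends to our infinite dimensional system the argument of Kotani [Ko] and Kotani–Simon [KS], which builds on Johnson–Moser [JM].

Section 5 is the core of the paper. At fixed ratio $\tau=\xi/\ell$ between the longitudinal and transverse wave numbers, the Green function has an expansion in powers of $1/\ell$. We estimate its $j$-th coefficient in two ways.

- If the Green function is reflectionless, the coefficient is at most $C^jj!$ for small $\tau$. This is in the spirit of Marchenko's theory of reflectionless potentials [Ma], and the proof is a Cauchy integral argument of Ramis–Sibuya type.
- At the complex turning point $\tau^2=-|Z_\alpha|^2$, its leading singularity has size at least $c^j(j!)^2\,|\partial_t|Z_\alpha|^2|^{2j}$.

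The coefficients are algebraic in $\tau$, of degree $O(j)$, so Bernstein's lemma makes the two estimates comparable. Pérez-Marco [PM] used polynomial extrapolation in this way for Birkhoff normal forms. It follows that $|Z_\alpha|$ does not depend on time. In Section 6 we check that only still water has this property.

## 2. The linearized equations in particle labels

**Notation.** We fix $\mu$. We write $H^s$ for the Sobolev space of functions of $\alpha$ with Fourier modes $\xi\in\mu+\mathbb Z$. The $L^2$ product $\langle\cdot,\cdot\rangle$ is linear in the first entry. We set
$$\mathcal H^s:=H^{s+1/4}\times H^{s-1/4}.$$
Functions of $\theta$ are evaluated at $\theta+\omega t$ when they appear in an evolution equation.

Put $\varphi=\phi(t,X)$, $p=-X_\alpha\hat\eta(t,X)$ and $u=(\varphi,p)$. Then (1.4) becomes
$$
u_t=\mathcal A(\theta+\omega t,z)u,\qquad \mathcal A=\begin{pmatrix}0&m^{-1}\\-\mathcal G&0\end{pmatrix},\qquad z=\ell^2,\tag{2.1}
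$$
and the energy space becomes $\mathcal H^{1/4}$. We keep the letter $U$ for the propagator.

The operator $\mathcal G$ is defined for all $z\in\mathbb C\setminus(-\infty,0]$ as follows. Let $\Omega$ be one period of the fluid domain. Let $\Phi=\mathcal P(z)\varphi$ solve $\Delta\Phi=z\Phi$ in $\Omega$, with $\Phi\circ Z=\varphi$, the Floquet condition, and a Neumann condition at the bottom (or decay, if $\mathtt h=\infty$). Then
$$\mathcal G(z)\varphi:=|Z_\alpha|\,(\partial_n\Phi)\circ Z .$$

For small $\beta_0$, the map $(\alpha,\beta)\mapsto Z(\alpha-i\beta)$, $0\le\beta\le\beta_0$, parametrizes a collar of the surface conformally. In these coordinates
$$
\Phi_{\alpha\alpha}+\Phi_{\beta\beta}=zw\Phi,\qquad \mathcal G\varphi=-\Phi_\beta|_{\beta=0},\qquad w:=|Z_\alpha(\alpha-i\beta)|^2=\sum_{i\ge0}w_i(\theta,\alpha)\beta^i .\tag{2.2}
$$
In particular $w_0=|Z_\alpha|^2$.

We use the following standard elliptic facts. They are uniform in $\theta$ and locally uniform in $z$. First, $\mathcal G$ is a classical pseudo-differential operator with symbol
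$$|\xi|+\frac{zw_0}{2|\xi|}+\cdots,$$
whose term of degree $1-k$ is a polynomial in $z$ of degree at most $k/2$. Next,
$$
c\|\varphi\|_{H^{-1/2}}\le\|\mathcal P\varphi\|_{L^2(\Omega)}\le C\|\varphi\|_{H^{-1/2}} .\tag{2.3}
$$
Green's formula gives
$$
\mathcal G(z)^*=\mathcal G(\bar z),\qquad \mathcal G(z)-\mathcal G(z')=(z-z')\,\mathcal P(\bar z')^*\mathcal P(z).\tag{2.4}
$$
Finally, if $\Delta_D$ is the Laplacian with Dirichlet condition at the surface,
$$
\mathcal P(\bar z)=\big(1+(z-\bar z)(\bar z-\Delta_D)^{-1}\big)\mathcal P(z).\tag{2.5}
$$

The Krein form
$$[u,u']:=-i\big(\langle p,\varphi'\rangle-\langle\varphi,p'\rangle\big)$$
is Hermitian and puts $\mathcal H^s$ in duality with $\mathcal H^{-s}$. By (2.4), $[\mathcal A(z)u,u']=-[u,\mathcal A(\bar z)u']$, and solutions of (2.1) satisfy
$$
\frac d{dt}[u,u]=-2\operatorname{Im}z\,\|\mathcal P\varphi\|^2_{L^2(\Omega)} .\tag{2.6}
$$

A change of labels $\alpha=\alpha(\alpha')$ multiplies $m$ by $d\alpha/d\alpha'$. Choose $d\alpha'/d\alpha$ proportional to $(\int m^{-1/2}d\theta)^{-2}$. This change is analytic and preserves the form (1.3). We may therefore assume that
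$$
\mathtt m:=\int m^{-1/2}\,d\theta\quad\text{does not depend on }\alpha.\tag{2.7}
$$

## 3. Normal form and Green function

We index the Fourier basis of $L^2\times L^2$ by $j=(\xi,\pm)$, and write $\langle j\rangle=(1+\xi^2)^{1/2}$.

**Lemma 3.1. (Normal form)** *Let $K\subset\mathbb C\setminus(-\infty,0]$ be compact and let $M>0$. For $z\in K$ there is a change of variables $a=\mathcal T(\theta,z)u$ which turns (2.1) into*
$$a_t=\big(\mathsf D(z)+R(\theta+\omega t,z)\big)a .$$
*For every $s$, the map $\mathcal T:\mathcal H^s\to H^s\times H^s$ is strongly continuous in $\theta$ and uniformly bounded, together with its inverse. The operator $R:H^{-M}\to H^M$ is uniformly bounded and continuous in $\theta$. The operator $\mathsf D$ is diagonal. Its entries $d_j(z)$ are purely imaginary for real $z$, and*
$$
\operatorname{Re}d_j(z)=\mp q_j\operatorname{Im}z+O(\langle j\rangle^{-7/2}),\tag{3.1}
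$$
*where the $q_j>0$ do not depend on $z$ and $q_j\langle j\rangle^{3/2}\to c_0>0$.*

*Proof.* Set
$$\sqrt2\,a_\pm=\langle D\rangle^{1/4}m^{1/4}\varphi\mp i\langle D\rangle^{-1/4}m^{-1/4}p .$$
Then $[u,u]=\|a_+\|^2-\|a_-\|^2$ and $a_t=iHa$. With $\mathsf J=\operatorname{diag}(1,-1)$, the operator $H$ has principal symbol $\mathsf J\,m^{-1/2}|\xi|^{1/2}$, and $\mathsf JH$ is self-adjoint for real $z$. Modulo order $-7/2$, $H$ is affine in $z$. The coefficient of $z$ has order $-3/2$, and its diagonal principal symbol is $\frac14\mathsf J\,m^{-1/2}w_0|\xi|^{-3/2}$.

We conjugate finitely many times by operators $e^{i\mathcal B}$. Each $\mathcal B$ is pseudo-differential and holomorphic in $z$, and $\mathsf J\mathcal B$ is self-adjoint for real $z$. The new Hamiltonian is
$$H+\omega\cdot\partial_\theta\mathcal B+i[\mathcal B,H]+\cdots .$$
There are three kinds of steps, each of which gains half an order.

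1. An off-diagonal term of order $r\le0$ is removed by an off-diagonal $\mathcal B$ of order $r-\frac12$. Its symbol is found by dividing by $2m^{-1/2}|\xi|^{1/2}$. We repeat this until the off-diagonal part has order $-2M$. The remaining steps act on the two diagonal entries separately.
2. A homogeneous diagonal symbol $h$ of order $r\le\frac12$ is replaced by its $\theta$-average by solving $\omega\cdot\partial_\theta b=\int h\,d\theta-h$. This is the only use of the Diophantine condition. By (2.7), the principal symbols become $\pm\mathtt m|\xi|^{1/2}$.
3. A homogeneous symbol $h(\alpha,\xi)$ of order $r\le0$ is replaced by its $\alpha$-average. The generator has order $r+\frac12$, is independent of $\theta$, and solves $\pm\mathtt m\,\partial_\xi|\xi|^{1/2}\,\partial_\alpha b=h-\frac1{2\pi}\int h\,d\alpha$.

The generators of positive order are diagonal, self-adjoint, independent of $z$, and of order $\frac12$. Their flows are therefore bounded on every $H^s$, and each commutator with them lowers the order by $\frac12$. This justifies the Lie expansions, as in [AB, BBHM]. We stop at order $-2M$ and obtain a Fourier multiplier which is real for real $z$.

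The $z$-dependent parts of the generators have order at most $-2$ in step 1, and at most $-1$ in steps 2 and 3. Hence terms that are nonlinear in $z$ remain of order at most $-7/2$. The coefficient of $z$ remains of order $-3/2$, and its diagonal principal symbol is only averaged. This gives (3.1), where $c_0$ is the mean of $m^{-1/2}w_0/4$. Finitely many entries can be adjusted at will by changing $R$. ∎

**Lemma 3.2.** *Let $z>0$. The exponent $\lambda$ is the same in all the spaces $\mathcal H^s$. It is nonnegative and equals the exponent for $t\to-\infty$. On each $\mathcal H^s$, the essential norm of $U(t;\theta)$ is bounded uniformly in $t$.*

*Proof.* The group $e^{t\mathsf D}$ is unitary and $R$ is smoothing, so in the variables $a$ the operator $U(t)-e^{t\mathsf D}$ is compact.

Let $s'\le s$, and write $U(t_2,t_1)$ for the propagator from $t_1$ to $t_2$. The two forms of Duhamel's formula give
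$$\|U(t,0)\|_s\le C+C\int_0^t\|U(t',0)\|_{s'}\,dt',\qquad \|U(0,-t)\|_{s'}\le C+C\int_0^t\|U(0,-t')\|_{s}\,dt' .$$
The exponents are nonnegative, since $U$ is a compact perturbation of a unitary operator. By Kingman's theorem and the two inequalities, they coincide. Finally $U$ preserves the Krein form, so $\|U^{-1}\|=\|U\|$ on $\mathcal H^0$. ∎

We now take $z$ nonreal. At most $C\delta^{-2/3}$ of the numbers $q_j$ lie in $[\delta,2\delta]$. Hence we can fix a sequence $\gamma_N\downarrow0$ such that
$$
|q_j-\gamma_N|\ge c\,\gamma_N^{5/3}\quad\text{for all }j .\tag{3.2}
$$

**Lemma 3.3. (Splittings)** *Let $z$ lie in a compact subset of $\mathbb C\setminus\mathbb R$. Let $\gamma=0$, or $\gamma=\pm\gamma_N\operatorname{Im}z$ with $N$ large. For $v\in\mathcal H^0$, the equation*
$$u_t=(\mathcal A-\gamma)u+\delta(t)v$$
*has a unique solution in $L^2(\mathbb R;\mathcal H^0)$ if $\gamma\ne0$, and in $L^2(\mathbb R;\mathcal H^{-3/4})$ if $\gamma=0$. Set $\Pi^\pm_\gamma v:=\pm u(0^\pm)$.*

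*(i) The operators $\Pi_\gamma^\pm$ are uniformly bounded on $\mathcal H^0$, and converge strongly to $\Pi_0^\pm$ as $N\to\infty$.*

*(ii) For $\gamma\neq0$ they are complementary projections, invariant under $U$. The range of $\Pi_\gamma^\pm$ consists of the data for which $e^{-\gamma t}U(t)v\in L^2(\mathbb R_\pm;\mathcal H^0)$. The range of $\Pi^-_\gamma$ for $\gamma>0$, and that of $\Pi^+_\gamma$ for $\gamma<0$, are finite dimensional and continuous in $\theta$.*

*Proof.* We work in the variables $a$ and write $R=W\tilde RW$, with $W=\langle D\rangle^{-4}$ and $\tilde R$ bounded. After moving finitely many entries of $\mathsf D$ into $R$, (3.1) and (3.2) give
$$
|\operatorname{Re}d_j|\ge c\langle j\rangle^{-3/2},\qquad|\operatorname{Re}d_j-\gamma|\ge c\max\{\langle j\rangle^{-5/2},|\gamma|^{5/3}\}.\tag{3.3}
$$
Define $K_\gamma=(\partial_t-\mathsf D+\gamma)^{-1}$ mode by mode. On the mode $j$, its norm on $L^2(\mathbb R)$ is $|\operatorname{Re}d_j-\gamma|^{-1}$. Its kernel has $L^2$ norm $(2|\operatorname{Re}d_j-\gamma|)^{-1/2}$. The equation with source $F$ is equivalent to
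$$
a=K_\gamma(F+Wh),\qquad(1-\tilde RWK_\gamma W)h=\tilde RWK_\gamma F .\tag{3.4}
$$

We first prove that $1-\tilde RWK_0W$ is invertible on $L^2(\mathbb R;L^2)$. Suppose that $u$ and $F$ belong to $L^2(\mathbb R;\mathcal H^2)$ and that $u_t=\mathcal Au+F$. Integrating (2.6) with this source and using (2.3), we get
$$\|\varphi\|^2_{L^2H^{-1/2}}\le C\|F\|_{L^2\mathcal H^2}\|u\|_{L^2\mathcal H^{-2}} .$$
The two equations bound $p$ in $H^{-1}(\mathbb R;H^{-1/2})$, and $p_t$ in $L^2(\mathbb R;H^{-3/2})$, by $\|\varphi\|_{L^2H^{-1/2}}+\|F\|_{L^2\mathcal H^2}$. They therefore bound $p$ in $L^2(\mathbb R;H^{-3/2})$. Hence
$$
\|u\|_{L^2\mathcal H^{-2}}\le C\|F\|_{L^2\mathcal H^2}.\tag{3.5}
$$
Applying (3.5) to $a=K_0Wh$ shows that $1-\tilde RWK_0W$ is bounded below.

An element of the kernel of its adjoint has the form $Wb$, where $b\in L^2(\mathbb R;H^2)$ solves the homogeneous adjoint equation. Through the Krein form, that equation is (2.1) at $\bar z$. So $b=0$ by (3.5), and invertibility follows.

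By (3.3), $\|W(K_\gamma-K_0)W\|\le C|\gamma|$. Thus (3.4) is uniquely solvable for large $N$ as well, with uniform bounds.

Now take $F=\delta(t)v$. The maps $v\mapsto WK_\gamma F$ and $h\mapsto(K_\gamma Wh)(0)$ are compact, and by (3.3) they converge in norm as $\gamma\to0$. So $\Pi_\gamma^\pm$ is the diagonal projection onto the modes with $\pm(\gamma-\operatorname{Re}d_j)>0$, plus a compact operator which is continuous in $\theta$ and converges in norm. This proves (i).

For $\gamma\ne0$, existence and uniqueness say that $\mathcal H^0$ is the direct sum of the two spaces described in (ii). These spaces are invariant by their definition. Finally, a compact projection has finite rank. ∎

**The Green function.** For $f\in H^{-1/4}$, let $u^f=(\varphi^f,p^f)$ be the solution with $\gamma=0$ and $v=(0,-f)$. Thus
$$(m\varphi^f_t)_t+\mathcal G\varphi^f=-\delta(t)f .$$
We define
$$g(\theta,z)f:=\varphi^f(0),\qquad g_f:=\langle gf,f\rangle .$$
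The operator $g:H^{-1/4}\to H^{1/4}$ is bounded.

It is also holomorphic in $z$. Indeed, $\mathcal A(z)-\mathcal A(z')$ maps $\mathcal H^{-3/4}$ to $\mathcal H^{3/4}$ with norm $O(|z-z'|)$. By (3.4), a source in $L^2\mathcal H^{3/4}$ produces a solution in $L^2\mathcal H^{-3/4}$ whose value at $t=0$ lies in $\mathcal H^0$. So a Neumann series applies.

Integrate (2.6) on each half-line, first for smooth $f$ and then by density. For $\operatorname{Im}z>0$ this gives $\pm[u^f,u^f](0^\pm)\ge0$ and
$$
[u^f,u^f](0^+)-[u^f,u^f](0^-)=2\operatorname{Im}g_f=2\operatorname{Im}z\int_{\mathbb R}\|\mathcal P\varphi^f\|^2dt .\tag{3.6}
$$
The two equalities also hold for $\operatorname{Im}z<0$. In particular $g_f$ maps the upper half-plane into itself when $f\ne0$.

Integration by parts gives $g(z)^*=g(\bar z)$, and also the following identity. Suppose that $\varphi\in H^1(\mathbb R;H^1)$ solves $(m\varphi_t)_t+\mathcal G(z)\varphi=-\delta(t)f+F$. Then, for smooth $h$,
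$$
\langle\varphi(0)-g(z)f,h\rangle=-\int_{\mathbb R}\langle F,\varphi^h_{\bar z}\rangle\,dt ,\tag{3.7}
$$
where $\varphi^h_{\bar z}$ is the Green solution at $\bar z$.

## 4. Vanishing exponents and the reflectionless property

Let $\mathcal D$ be the countable set of finite combinations of the $e^{i\xi\alpha}$ with coefficients in $\mathbb Q+i\mathbb Q$.

**Proposition 4.1.** *Suppose that $\lambda(\mu,\ell)=0$ for almost every $\ell>\ell_0$. Then, for almost every $\theta$ and all $f\in\mathcal D$,*
$$
\operatorname{Re}g_f(\theta,x+i0)=0\quad\text{for almost every }x>\ell_0^2 .\tag{4.1}
$$

*Proof.* Fix a closed disc $K\subset\{\operatorname{Re}z>\ell_0^2\}$ centered on the real axis. Let $z=x+i\varepsilon$, $\varepsilon>0$, lie in the concentric disc of half the radius. For $N$ large, set
$$E^-_N=\operatorname{Rg}\Pi^-_{\varepsilon\gamma_N},\qquad E_N^+=\operatorname{Rg}\Pi^+_{-\varepsilon\gamma_N}.$$
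These are finite dimensional invariant bundles over $\mathbb T^\nu$, and they increase with $N$. Define
$$L_N(z):=\int\log\big|\det U(1)|_{E_N^-}\big|\,d\theta-\int\log\big|\det U(1)|_{E_N^+}\big|\,d\theta .$$
The value does not depend on the continuous metrics used to compute the determinants. Replacing the time $1$ by $t$ multiplies it by $t$.

**Step 1: $L_N(z)\le C\varepsilon$, with $C$ independent of $N$.** By (3.1), the Hermitian part of $\mathsf D+R$ has trace norm at most some $C_K$ on $K$. Hence, for every $r$ and $t>0$, the subharmonic functions
$$z\mapsto\frac1t\int\log\big\|\textstyle\bigwedge^rU(\pm t;\theta,z)\big\|\,d\theta$$
are bounded above on $K$ by $C_K+Cr/t$. By hypothesis and Lemma 3.2, their upper limit as $t\to\infty$ is at most $0$ at almost every real point.

Apply the Poisson inequality in the upper half of $K$ and let $t\to\infty$. The upper limit at $z$ is at most $C_K$ times the harmonic measure of the semicircle. This is at most $C\varepsilon$, uniformly in $r$. Taking $r=\dim E_N^\mp$ proves the claim.

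**Step 2: a lower bound.** By (2.6), the form $\pm[\cdot,\cdot]$ is positive definite on $E_N^\pm$. Choose orthonormal bases for these two forms, denote their union by $(\varphi_k,p_k)_k$, and put $S_N=\sum_k\|\mathcal P\varphi_k\|^2$. Differentiating the Gram determinants by (2.6) gives
$$L_N=\varepsilon\int S_N\,d\theta .$$

Let $(e_i)$ be any orthonormal basis of $L^2(\Omega)$, and let $f_i=\mathcal P^*e_i$. By Parseval's identity, $S_N$ increases to
$$S=\sum_i\big(\sigma^+(f_i)+\sigma^-(f_i)\big),\qquad\sigma^\pm(f):=\sup_{0\ne u\in\bigcup_NE_N^\pm}\frac{|\langle\varphi,f\rangle|^2}{|[u,u]|}.$$
Thus $L:=\lim L_N=\varepsilon\int S\,d\theta$, and $0\le L\le C\varepsilon$.

By Lemma 3.3(i), $u^f(0^\pm)$ lies in the closure of $\bigcup_NE_N^\pm$. Therefore
$$|g_f|^2\le\sigma^\pm(f)\,\big|[u^f,u^f](0^\pm)\big| .$$
Take square roots, add the two inequalities, and use Cauchy–Schwarz and (3.6). This gives $\sigma^+(f)+\sigma^-(f)\ge2|g_f|^2/\operatorname{Im}g_f$.

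By (2.3), $\mathcal P:H^{1/4}\to L^2(\Omega)$ is Hilbert–Schmidt, so $\mathcal Pg\mathcal P^*$ is trace class. Summing over the $i$ with $f_i\neq0$, we obtain
$$
S\ge2\sum_i\frac{|g_{f_i}|^2}{\operatorname{Im}g_{f_i}}=2\operatorname{Im}\operatorname{tr}(\mathcal Pg\mathcal P^*)+2\sum_i\frac{(\operatorname{Re}g_{f_i})^2}{\operatorname{Im}g_{f_i}} .\tag{4.2}
$$
In particular $\sum_i|g_{f_i}|\le S/2$ for every basis. Using eigenbases of the real and imaginary parts of $\mathcal Pg\mathcal P^*$, we deduce the trace norm bound
$$
\|\mathcal Pg\mathcal P^*\|_1\le S .\tag{4.3}
$$

**Step 3: $L$ is harmonic.** Let $\Pi(z)$ be one of the two finite rank projections above. For $z'$ near $z$, a Neumann series gives $\Pi(z')=\Pi(z)+O(|z'-z|)$, uniformly in $\theta$. The small change of $\gamma$ does not affect the projection, because the ranges are nested and their dimension is locally constant.

If $u$ solves (2.1) at $z'$, then $\Pi(z)u$ solves (2.1) at $z$ with source $\Pi(z)(\mathcal A(z')-\mathcal A(z))u$. By Liouville's formula, the mean growth rate of the determinant on the range therefore changes by
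$$\operatorname{Re}\Big((z'-z)\int\operatorname{tr}(\Pi\,\partial_z\mathcal A)\,d\theta\Big)+O(|z'-z|^2).$$

The operator $\partial_z\mathcal A:(\varphi,p)\mapsto(0,-\partial_z\mathcal G\,\varphi)$ has order $-3/2$ on $\mathcal H^0$, so it is trace class. By Lemma 3.3(i), the traces converge boundedly, locally in $z$, to
$$\operatorname{tr}(\Pi_0^\pm\partial_z\mathcal A)=\pm\operatorname{tr}(g\,\partial_z\mathcal G).$$
Hence $L$ is $C^1$, and
$$\partial_xL=-2\operatorname{Re}\int\operatorname{tr}(g\,\partial_z\mathcal G)\,d\theta,\qquad\partial_\varepsilon L=2\operatorname{Im}\int\operatorname{tr}(g\,\partial_z\mathcal G)\,d\theta .$$
The integral is holomorphic in $z$, so $L$ is harmonic. Since $0\le L\le C\varepsilon$, it extends harmonically across the real axis by reflection. Consequently
$$
L/\varepsilon-\partial_\varepsilon L\to0\quad\text{as }\varepsilon\downarrow0 .\tag{4.4}
$$

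**Step 4: conclusion.** By (2.4), $\partial_z\mathcal G=\mathcal P(\bar z)^*\mathcal P(z)$. Then (2.5), (4.3) and $\int S\,d\theta\le C$ give
$$\partial_\varepsilon L=2\int\operatorname{Im}\operatorname{tr}(\mathcal Pg\mathcal P^*)\,d\theta+O(\varepsilon).$$

Let $0\ne f\in\mathcal D$. By (2.3), $\mathcal P^*$ maps $L^2(\Omega)$ onto $H^{1/2}$, with a uniformly bounded right inverse. So we can choose $e_1$ such that $f_1=c_1f$, with $c_1\ge c(f)>0$. Now (4.2) and (4.4) yield
$$2c(f)^2\int\frac{(\operatorname{Re}g_f)^2}{\operatorname{Im}g_f}(\theta,x+i\varepsilon)\,d\theta\le\frac L\varepsilon-\partial_\varepsilon L+C\varepsilon\to0 .$$
For each $\theta$, the function $g_f$ has finite boundary values at almost every $x$. Fatou's lemma and Fubini's theorem give (4.1) on the real diameter of the smaller disc. Countably many such discs cover the half-line. ∎

## 5. Expansion of the Green function and rigidity

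**Proposition 5.1.** *Suppose that, for some $\theta$, (4.1) holds for all $f\in\mathcal D$. Then $\omega\cdot\partial_\theta w_0(\theta,\alpha)=0$ for every $\alpha$.*

The rest of this section proves this proposition. We fix $\theta$, and regard $m$ and $w$ as functions of $t$.

By (4.1), the bounded harmonic function $\arg g_f-\pi/2$ has zero boundary values on $(\ell_0^2,\infty)$. By reflection, $g_f$ continues from the upper half-plane to $\mathbb C\setminus(-\infty,\ell_0^2]$. The continuation has positive imaginary part, and equals $-g_f(z)$ for $\operatorname{Im}z<0$.

Harnack's inequality in the variable $(z-\ell_0^2)^{1/2}$ bounds the continuation in terms of $|g_f(i)|\le C\|f\|^2_{L^2}$. By polarization and density, we obtain a holomorphic operator function $\tilde g$ such that
$$
\tilde g(z)=\pm g(z)\ \text{ for }\pm\operatorname{Im}z>0,\qquad\|\tilde g(z)\|_{L^2\to L^2}\le C|z|^{1/2}\ \text{ for }\operatorname{Re}z\ge0,\ |z|\ge C .\tag{5.1}
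$$
This is the only way in which the hypothesis is used.

### 5.1. A boundary layer approximation

We seek solutions of (2.2), with $z=\ell^2$, of the form $e^{i\xi\alpha}\Psi(t,\alpha,s)$, where $s=\ell\beta$. Set
$$\tau=\xi/\ell,\qquad\rho=(w_0+\tau^2)^{1/2},\qquad\kappa=(-\ell)^{1/2},\quad\operatorname{Re}\kappa>0 .$$
The interior equation becomes $\Psi_{ss}-\rho^2\Psi=\sum_{i\ge1}\ell^{-i}E_i\Psi$, where
$$E_1=sw_1-2i\tau\partial_\alpha,\qquad E_2=s^2w_2-\partial_\alpha^2,\qquad E_i=s^iw_i\quad(i\ge3).$$

We treat $\tau$ as an independent complex parameter with $|\tau|\le\tau_0$, and let $\ell$ vary in
$$\Sigma=\{\pi/4\le\arg\ell\le7\pi/4,\ |\ell|\ge1\}.$$
We define $\Psi_j$, with trace $\varphi_j=\Psi_j|_{s=0}$, by
$$
(\partial_s^2-\rho^2)\Psi_j=\sum_{i=1}^jE_i\Psi_{j-i},\qquad-\partial_t(m\partial_t\varphi_j)-\kappa^2\partial_s\Psi_j|_{s=0}=\delta_{j0}\,\delta(t).\tag{5.2}
$$
For functions that are periodic in $\alpha$ and holomorphic in $(\alpha,s)$, set
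$$\|\Psi\|_\sigma:=\sup\big\{e^{\sigma|s|}\|\Psi(\cdot,\alpha,s)\|_{L^2(\mathbb R)}:\ |\operatorname{Im}\alpha|<\sigma,\ |\arg s|<\pi/3\big\}.$$

We choose $\sigma_0$ and $\tau_0$ small. Then, for $|\operatorname{Im}\alpha|<\sigma_0$ and all $t$, we have $|w_i|\le C^{i+1}$. Moreover $m$ and $\rho$ are bounded, bounded away from zero, and have argument at most $\pi/24$ in modulus.

**Lemma 5.2.** *The functions $\Psi_j$ exist, are holomorphic in $(\ell,\tau)$, and for $j\le N$, $N\ge1$, satisfy*
$$\|\Psi_j\|_{\sigma_0/2}+\sup_{\alpha\in\mathbb R}|\kappa\varphi_j(0,\alpha)|\le C(CN)^j .$$

*Proof.* Consider $(\partial_s^2-\rho^2)\Psi=F$ with the homogeneous boundary condition in (5.2). Write $\Psi=\Psi^D+\varphi e^{-\rho s}$, where $\Psi^D$ vanishes at $s=0$. On each ray, $\Psi^D$ is given by variation of constants, with an exponentially decaying kernel. So $\|\Psi^D\|_\sigma\le C\|F\|_\sigma$ for $\sigma\le\sigma_0$. The trace must solve
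$$-(m\varphi_t)_t+\kappa^2\rho\varphi=-\kappa^2\int_0^\infty e^{-\rho s}F\,ds .$$

On $\Sigma$ we have $|\arg\kappa|\le3\pi/8$. After multiplication by $|\kappa|/\kappa$, the form of this equation is therefore coercive for the norm $(\|\varphi_t\|^2+|\kappa|^2\|\varphi\|^2)^{1/2}$. The Lax–Milgram lemma gives
$$
\|\Psi\|_\sigma+|\kappa|^{-1/2}\sup_\alpha|\varphi(0,\alpha)|\le C\|F\|_\sigma .\tag{5.3}
$$
In the same way, $\|\Psi_0\|_{\sigma_0}\le C|\kappa|^{-3/2}$ and $|\varphi_0(0,\alpha)|\le C|\kappa|^{-1}$.

Let $\varsigma=\sigma_0/(2N)$. Cauchy's estimates and the bound $|s|^ie^{-i\varsigma|s|}\le\varsigma^{-i}$ give
$$\|E_i\Psi\|_{\sigma-i\varsigma}\le(C/\varsigma)^i\|\Psi\|_\sigma .$$
By induction, $\|\Psi_j\|_{\sigma_0-j\varsigma}\le C|\kappa|^{-3/2}(CN)^j$. The bound on $\varphi_j(0,\alpha)$ follows from (5.3). ∎

Define
$$P_N(\alpha;\ell,\tau):=\kappa\sum_{j<N}\ell^{-j}\varphi_j(0,\alpha).$$
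If $C_1$ is large enough, $P_N$ is bounded by a fixed constant for $|\ell|\ge C_1N$.

**Lemma 5.3.** *For $C_1$ large, $\xi\in\mu+\mathbb Z$, $\arg\ell=\pm\pi/4$ and $|\ell|\ge C_1(N+|\xi|)$,*
$$\big\|\kappa e^{-i\xi\alpha}g(\ell^2)e^{i\xi\alpha}-P_N(\cdot\,;\ell,\xi/\ell)\big\|_{L^2}\le|\ell|^2\,(C_1N/|\ell|)^N .$$

*Proof.* Let $\chi(\beta)$ be a cutoff which equals $1$ near $0$ and has small support. Set
$$\Phi^a=\chi(\beta)\,e^{i\xi\alpha}\sum_{j<N}\ell^{-j}\Psi_j(t,\alpha,\ell\beta),\qquad\mathcal E=(\Delta-z)\Phi^a .$$
Up to a bounded factor, $\mathcal E$ consists of the terms $\ell^{2-i-j}E_i\Psi_j$ with $j<N\le i+j$, together with terms containing derivatives of $\chi$.

The latter are $O(|\ell|^2e^{-c|\ell|})$, and $e^{-c|\ell|}\le(N/c|\ell|)^N$. For the former we use Lemma 5.2, Cauchy's estimates, and
$$\sum_{i\ge k}|w_i|\beta^ie^{-\sigma_0|\ell|\beta/2}\le C(CN/|\ell|)^{k}\qquad(1\le k\le N).$$
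Altogether,
$$\|\mathcal E\|_{L^2(\mathbb R;L^2(\Omega))}\le CN|\ell|^2(CN/|\ell|)^N .$$

Let $\varphi^a$ be the trace of $\Phi^a$. The boundary condition in (5.2) holds exactly, so Green's formula gives
$$(m\varphi^a_t)_t+\mathcal G\varphi^a=-\delta(t)e^{i\xi\alpha}-\mathcal P(\bar z)^*\mathcal E .$$
By (3.7), (3.6) and (5.1), for smooth $h$,
$$|\langle\varphi^a(0)-ge^{i\xi\alpha},h\rangle|\le\|\mathcal E\|\,\Big(\frac{|\operatorname{Im}g_h|}{|\operatorname{Im}z|}\Big)^{1/2}\le C|\ell|^{-1/2}\|\mathcal E\|\,\|h\|_{L^2}.$$
Multiplying by $|\kappa|=|\ell|^{1/2}$ proves the lemma. ∎

### 5.2. The coefficients at the turning point

From now on, $m$, $w_0$ and $\rho$ denote values at $t=0$, and we put $b:=\partial_tw_0(0,\alpha)$.

**Lemma 5.4.** *As $\ell\to-\infty$, uniformly for real $\alpha$ and $|\tau|\le\tau_0$,*
$$P_N=\sum_{j<N}\Gamma_j(\alpha,\tau)\,\ell^{-j}+O(|\ell|^{-N}),\qquad\Gamma_j=\rho^{-\frac12-5j}Q_j(\alpha;\tau,\rho).$$
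*Here $Q_j$ does not depend on $N$, and is a polynomial in $(\tau,\rho)$ of degree at most $4j$. Moreover*
$$
|Q_j(\alpha;\tau,0)|\ge\tfrac12\,15^{-j}(j!)^2\,m^{j-\frac12}|b|^{2j}.\tag{5.4}
$$

*Proof.* Here $\kappa\to+\infty$ and $\ell=-\kappa^2$. Put $r=\kappa t$ and Taylor expand the coefficients at $t=0$. The equations then have a unique decaying formal solution $\kappa^{-1}\sum_k\kappa^{-k}\hat\Psi_k(r,\alpha,s)$, whose terms we compute below. These terms decay exponentially in $r$ and $s$. So the Taylor remainders in (5.2) are of arbitrarily high order in $\kappa^{-1}$, and the coercive estimates of Lemma 5.2 show that the formal expansion is asymptotic.

Use the variables $S=\rho s$ and $Y=(\rho/m)^{1/2}|r|$. Divide the interior equation by $\rho^2$, and the rescaled boundary equation by $\rho$. The leading problem then has constant coefficients. Its interior operator is $\partial_S^2-1$, and its boundary operator is $-\partial_Y^2-\partial_S$. In particular
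$$\hat\Psi_0=\tfrac12(m\rho)^{-1/2}e^{-Y-S}.$$
Solving the leading problem preserves the class of polynomials in $(Y,S)$ times $e^{-Y-S}$, as well as parity in $r$.

On such functions, with coefficients that are powers of $\rho$ times polynomials in $(\tau,\rho)$, the derivative $\partial_\alpha$ costs a factor $\rho^{-2}$ and raises the degree in $(\tau,\rho)$ by at most $2$. The perturbations of order $\kappa^{-k}$ are therefore the following.

| Perturbation | Order $k$ | Power of $\rho$ |
|---|---|---|
| $\rho^{-2}r^{a}s^{a'}$, from $w$ | $a+2a'\ge1$ | $\rho^{-5k/2}\,\rho^{2k-2}$ |
| $\rho^{-2}\tau\partial_\alpha$ | $2$ | $\rho^{-5}\,\rho$ |
| $\rho^{-2}\partial_\alpha^2$ | $4$ | $\rho^{-10}\,\rho^4$ |
| $\rho^{-1}\partial_r\,r^k\partial_r$, from $m$ | $k\ge1$ | $\rho^{-5k/2}\,\rho^{2k}$ |

Each of them has parity $(-1)^k$ in $r$. After the factor $\rho^{-5k/2}$ is removed, each raises the degree in $(\tau,\rho)$ by at most $2k$. By induction,
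$$\hat\Psi_k=(\operatorname{sgn}r)^k\rho^{-\frac12-\frac{5k}2}\,\hat Q_k(\alpha;\tau,\rho,Y,S)\,e^{-Y-S},$$
where $\hat Q_k$ is a polynomial of degree at most $2k$ in $(\tau,\rho)$. For odd $k$ the trace is odd and continuous in $r$, so it vanishes at $r=0$. This proves the stated form of the expansion.

In the table, the only perturbation without an extra factor $\rho$ is the first one with $(a,a')=(1,0)$. So $Q_j(\alpha;\tau,0)$ can be computed from the model in which $m$ is constant and the interior equation is $\Psi_{ss}=(\rho^2+bt)\Psi$. The trace in this model solves
$$-m\varphi_{tt}+\kappa^2q\varphi=\delta(t),\qquad q=(\rho^2+bt)^{1/2}.$$
Only the Taylor series of $q$ matters, so we may modify $q$ away from $t=0$ to make it bounded and positive.

The diagonal Green function $\mathsf R(t)$ of this scalar equation is a product of two homogeneous solutions. Hence it satisfies the Gelfand–Dickey equation
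$$m\mathsf R'''=4\kappa^2q\mathsf R'+2\kappa^2q'\mathsf R .$$
By the scaling just described, its expansion has the form
$$\kappa\mathsf R\sim\sum_j r_j\,\kappa^{-2j}m^{j-\frac12}b^{2j}(\rho^2+bt)^{-\mathsf e_j},\qquad\mathsf e_j=\tfrac14+\tfrac52j,\quad r_0=\tfrac12 .$$
If $b=0$ there is nothing more to prove. Otherwise, substitution gives
$$r_{j+1}=\frac{\mathsf e_j(\mathsf e_j+1)(\mathsf e_j+2)}{10(j+1)}\,r_j\ge\frac{(j+1)^2}{15}\,r_j ,$$
and (5.4) follows. ∎

### 5.3. Proof of Proposition 5.1

Write $\Gamma_j=\sum_i\Gamma_{j,i}(\alpha)\tau^i$. Fix $n\ge1$ and $\xi\in\mu+\mathbb Z$, and set $N=n+4$ and $R_0=C_2(N+|\xi|)$, with $C_2$ large. For $|\ell|>R_0$, define the $L^2$-valued function
$$
P(\ell):=\begin{cases}P_N(\cdot\,;\ell,\xi/\ell)&\text{if }\ell\in\Sigma,\\[1mm]-i\ell^{1/2}e^{-i\xi\alpha}\,\tilde g(\ell^2)e^{i\xi\alpha}&\text{if }|\arg\ell|<\pi/4 .\end{cases}
$$
On the rays $\arg\ell=\pm\pi/4$ we have $\kappa=\mp i\ell^{1/2}$. By (5.1), the second expression therefore equals $\kappa e^{-i\xi\alpha}g(\ell^2)e^{i\xi\alpha}$ on *both* rays.

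Thus $P$ is holomorphic away from the two rays, and $\|P\|\le C|\ell|^2$. By Lemma 5.3, its jumps across the rays are at most $|\ell|^2(R_0/|\ell|)^N$.

Extend $P$ by zero to $|\ell|<R_0$. Subtract the Cauchy integrals of its jumps across the circle and the two rays. What remains is entire and tempered, hence a polynomial. In the Cauchy integrals we expand
$$\frac1{\ell-\ell'}=\sum_{k=1}^n\frac{\ell'^{\,k-1}}{\ell^k}+\frac{\ell'^{\,n}}{\ell^n(\ell-\ell')} .$$
Since $N=n+4$, all the resulting integrals converge. So the coefficient of $\ell^{-n}$ in the expansion of $P$ as $\ell\to-\infty$ has norm at most $CR_0^{n+2}$. Lemma 5.4 identifies this coefficient, and we obtain
$$
\Big\|\sum_{i+j=n}\Gamma_{j,i}\,\xi^i\Big\|_{L^2}\le\big(C(n+|\xi|)\big)^{n+2}.\tag{5.5}
$$

The sum in (5.5) is a polynomial in $\xi$ of degree at most $n$. Lagrange interpolation at $\xi=\mu,\dots,\mu+n$ bounds it by $C^nn^{n+2}$ on the complex circle $|\xi|=n$. Cauchy's inequality and $n^j\le e^nj!$ then give
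$$\|\Gamma_{j,i}\|_{L^2}\le C^nn^{j+2}\le C_3^{\,i+j+1}j!\,.$$
It follows that $\sum_{i,j}(2C_3)^{-i-j}|\Gamma_{j,i}(\alpha)|/j!$ is finite for almost every $\alpha$. For such an $\alpha$, there are $C$ and $\tau_1>0$ with
$$
|Q_j(\alpha;\tau,\rho)|\le C^{j+1}j!\qquad\text{for }|\tau|\le\tau_1,\ \ \rho=(w_0+\tau^2)^{1/2}.\tag{5.6}
$$

Parametrize the conic $\rho^2=w_0+\tau^2$ by
$$\tau=\tfrac12\sqrt{w_0}\,(\mathsf y-\mathsf y^{-1}),\qquad\rho=\tfrac12\sqrt{w_0}\,(\mathsf y+\mathsf y^{-1}).$$
Then $\mathsf y^{4j}Q_j$ is a polynomial in $\mathsf y$ of degree at most $8j$. By (5.6), it is bounded by $C^{j+1}j!$ on a fixed disc around $\mathsf y=1$.

Bernstein's lemma says that a polynomial of degree $d$, bounded by $A$ on a disc, is bounded by $Ak^d$ on the concentric disc which is $k$ times larger. So the same bound holds, with a larger $C$, at $\mathsf y=i$. At that point $\rho=0$, and (5.4) gives
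$$(j!)^2|b|^{2j}\le C^{j+1}j!\qquad\text{for all }j .$$
Hence $b=0$ for almost every $\alpha$, and by continuity for every $\alpha$. ∎

## 6. Proof of Theorem 1.3 and Corollary 1.4

**Lemma 6.1.** *A smooth long-crested solution with $\partial_t|Z_\alpha|^2\equiv0$ is still water.*

*Proof.* Fix $t$, and let $F$ be the complex conjugate of the fluid velocity. It is holomorphic, and $F(Z)=\bar Z_t$. Therefore
$$0=\tfrac12\partial_t|Z_\alpha|^2=\operatorname{Re}\big(F'(Z)Z_\alpha^2\big).$$
Let $\mathsf f$ be a conformal map from a horizontal strip, or a half-plane if $\mathtt h=\infty$, onto the fluid, commuting with the period. The function $\mathsf q=F'(\mathsf f)\,\mathsf f'^{\,2}$ is holomorphic and periodic. It is purely imaginary on the upper boundary, where $\mathsf f'$ is a positive multiple of $Z_\alpha$.

In finite depth, $\mathsf q$ is real on the bottom. So $\mathsf q^2$ is real on the whole boundary and is constant. Then $\mathsf q$ is a constant which is both real and imaginary, and $\mathsf q=0$. In infinite depth, $\mathsf q$ tends to zero at depth, and the maximum principle again gives $\mathsf q=0$.

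Thus $F$ is constant in space. The condition at the bottom and the periodicity of the potential force $F=0$. Hence $Z_t\equiv0$. By (1.2), $Z_\alpha$ is real, so the surface is flat. ∎

**Proof of Theorem 1.3.** Suppose that the set in the statement has measure zero. Since $\lambda\ge0$, we have $\lambda(\mu,\ell)=0$ for almost every $\ell>\ell_0$. By Propositions 4.1 and 5.1, $\omega\cdot\partial_\theta w_0=0$ for almost every $\theta$, and hence for every $\theta$. By Lemma 6.1 the wave is still water, a contradiction.

For the last assertion, Kingman's theorem gives $t^{-1}\log\|U(t;\theta)\|\to\lambda$ for almost every $\theta$. By the uniform boundedness principle, a residual set of initial data then has upper growth rate $\lambda$. ∎

**Proof of Corollary 1.4.** We first check Definition 1.2.

(a) The relative velocity $V-c$ does not vanish, by Hopf's lemma for the relative stream function. Labelling the particles by their time of flight gives $X-ct=\Xi(\alpha+\omega t)$, where $\omega\neq0$ and $\Xi(\alpha)-\alpha$ is analytic and periodic. This is (1.3) with $\nu=1$.

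(b) The function $V$ is odd in $t$, so $X$ is even in $t$. In particular $X(T/2,\alpha)=X(-T/2,\alpha)$. Since $V$ is $T$-periodic, so is $X$. This is (1.3) with $\nu=1$ and $\mathtt v=0$.

(c) By the Herman–Yoccoz theorem [Yo], an analytic circle diffeomorphism with Diophantine rotation number is analytically conjugate to a rotation. After relabelling, we thus have
$$Z(t+T,\alpha)=Z(t,\alpha+\vartheta)+x_0,$$
with $\vartheta/2\pi$ Diophantine. The function $Z(t,\alpha-\vartheta t/T)-\alpha-x_0t/T$ is periodic in both variables. This gives (1.3) with $\omega=(2\pi/T,\vartheta/T)$.

In all three cases, the different phases $\theta$ correspond to translations of time, space and labels. So the period map
$$\mathcal M:(\hat\eta,\phi)(0,\cdot)\mapsto(\hat\eta,\phi)(T,\cdot+x_0)$$
has spectral radius $e^{T\lambda}$. By Lemma 3.2, its essential spectral radius is at most $1$ in every Sobolev space.

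If $\lambda>0$, then $\mathcal M$ has an isolated eigenvalue $\varrho$ of finite multiplicity with $|\varrho|>1$. The operator $\mathcal M-\varrho$ is Fredholm of index zero in every Sobolev space, so its kernel consists of smooth functions. Since $\mathcal M$ is norm continuous in $\ell$, the existence of such an eigenvalue is an open condition. Theorem 1.3 shows that the set of these $\ell$ is unbounded.

In case (a), the linearized flow in the moving frame is a group commuting with $\mathcal M$. It preserves the finite dimensional eigenspace of $\varrho$, and on that space its generator has an eigenvalue with real part $T^{-1}\log|\varrho|>0$. ∎
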